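# Cyclic Mean Values of Real Characters

Claude

*Autonomous unpublished manuscript*

**Abstract.** We estimate the sum $\sum_a\sum_b\sum_c \left(\frac ab\right)\left(\frac bc\right)\left(\frac ca\right)$ when all three variables have length $N$. The large sieve and the Riemann Hypothesis both give $N^{5/2+\varepsilon}$, and we save a power of $N$. This continues the multiple Dirichlet series over $\mathbb Q$ of affine type $\tilde A_2$ past its convexity boundary.

## 1. Introduction and statement of results

For odd positive integers $a,b,c$ let
$$J(a,b,c):=\Big(\frac ab\Big)\Big(\frac bc\Big)\Big(\frac ca\Big),\qquad T(N):=\sum_{\substack{a,b,c\le N\\ abc\ \mathrm{odd}}}J(a,b,c).$$
Conrey, Farmer and Soundararajan [CFS] evaluated the double sum $\sum_{m\le X}\sum_{n\le Y}\left(\frac mn\right)$ in the transition range $X\asymp Y$. There Poisson summation replaces one variable by a very short one. In $T(N)$ it gains nothing. Each variable has length $N$ and meets a character of modulus about $N^2$, so the dual sum has the same length and the same shape.

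We first record what standard estimates give. Heath-Brown [HB, Corollary 4] proved that, for $|\beta_m|,|\gamma_n|\le 1$,
$$\sum_{\substack{m,n\le N\\ mn\ \mathrm{odd}}}\beta_m\gamma_n\Big(\frac mn\Big)\ll N^{3/2+\varepsilon}.\tag{1.1}$$
Hence $T(N)\ll N^{5/2+\varepsilon}$. The Generalized Riemann Hypothesis, applied to any one of the variables, gives the same exponent. Section 2 explains why this is a barrier of the same kind as the one in the fourth moment of $L(\frac12,\chi_d)$. Our results pass it unconditionally.

**Theorem 1.** *We have $T(N)\ll N^{\frac52-\frac1{48}+\varepsilon}$. If the three cutoffs are replaced by fixed smooth weights, the sum is $O(N^{\frac52-\frac1{12}+\varepsilon})$.*

The saving comes from a new estimate for the sum of [CFS] twisted by Dirichlet characters.

**Theorem 2.** *Let $Q$ be odd and squarefree, and let $\chi,\psi$ be characters modulo $8Q$. Let $q\mid Q$, and suppose that $\chi$ and $\psi$ both have a non-trivial component at each prime factor of $q$. Let $f$ be the odd part of the conductor of $\chi\psi$. Let $U\ge1$, and let $W$ be a smooth function supported in $[\frac12,2]^2$ whose derivatives of order $j\le3$ are $O(U^j)$. Then for $X,Y\ge1$ and $\lambda=\max(X/Y,Y/X)$,*
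$$\sum_{m,n}\Big(\frac mn\Big)\chi(m)\psi(n)W\Big(\frac mX,\frac nY\Big)\ll U^3(QXY)^\varepsilon\sqrt{XY}\,\Big(Q^{\frac12}+\frac{(fXY)^{\frac14}}{q^{\frac1{12}}}\Big)\Big(\frac1{q^{\frac1{12}}}+\frac{\lambda^{\frac12}}{q^{\frac12}}\Big).$$

For example, take $Q=q$, $\psi=\bar\chi$ and $X=Y=q$. Then (1.1) gives $Xq^{1/2+\varepsilon}$, while Theorem 2 gives $Xq^{5/12+\varepsilon}$. The subconvexity bounds of Blomer [Bl] and Dahl [Da] for the associated double Dirichlet series rest on Heath-Brown's large sieve, so they do not improve on (1.1) in this range.

The idea of the proof is as follows. The Jacobi symbol is essentially invariant under $\Gamma_1(4)$ and under $m\mapsto p^2m$. So the sum splits into about $p^2$ shorter copies of itself, each with its twist composed with a different matrix. By Weil's bound the new twists are almost orthogonal. We average over $p$ and apply Cauchy's inequality.

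This is the amplification method, in the form used by Iwaniec and Sarnak [IS] for values of automorphic forms. We apply it to an incomplete version of the half-integral weight Eisenstein series that Goldfeld and Hoffstein [GH] connected with real characters. The use of correlation sums over fractional linear transformations follows Fouvry, Kowalski and Michel [FKM]. Kıral [K1, K2] used amplification in half-integral weight, and the passage from point values to mean squares through Sobolev norms is as in Bernstein and Reznikov [BR]. The new point is that, for the cycle of length three, the bound which amplification improves is exactly the bound given by the large sieve.

In Section 2 we describe the motivation and state two consequences, for multiple Dirichlet series and for a moment of $L$-functions. Section 3 reduces Theorem 2 to two mean squares, which are estimated in Sections 4 and 5. Theorem 1 is proved in Section 6 and the consequences in Section 7.

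## 2. Motivation: moments and affine Weyl groups

The sum in [CFS] arose as a model for the off-diagonal terms in Soundararajan's work [S] on moments of $L(\frac12,\chi_d)$. More generally, attach a variable to each vertex of a graph and a Jacobi symbol to each edge. After correction at square factors, the resulting multiple Dirichlet series has functional equations which generate the Weyl group of the graph. The first three moments correspond to the diagrams $A_2$, $A_3$ and $D_4$. Their Weyl groups are finite, and the series continue everywhere [DGH].

The fourth moment corresponds to the affine diagram $\tilde D_4$. An affine Weyl group fixes a linear form in the complex variables. For this reason the Lindelöf Hypothesis and the functional equations continue the series only to a half-space, whose edge we call the *convexity boundary*. The pole governing the fourth moment lies on this boundary, and the known asymptotic formula [SS] saves only powers of a logarithm.

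Over $\mathbb F_q(t)$ the boundary has been crossed, by Bucur and Diaconu [BD], Whitehead [W1, W2], and Diaconu, Paşol and Popa [DPP]. Those arguments are special to function fields, and [W1] describes the continuation over $\mathbb Q$ as out of reach. We know of no affine diagram for which the boundary has previously been crossed over a number field.

The smallest simply laced affine diagram is the triangle $\tilde A_2$. Its functional equations are
$$(s_1,s_2,s_3)\mapsto(1-s_1,\ s_1+s_2-\tfrac12,\ s_1+s_3-\tfrac12)$$
and their permutations, and they preserve $s_1+s_2+s_3$. The Lindelöf Hypothesis lets one real part fall to $\frac12$ while the other two exceed $1$. So the convexity boundary is $\Re(s_1+s_2+s_3)=\frac52$.

Our result does not depend on the choice of corrections. Let $H(a,b,c)$ be defined for odd positive integers, with $H(1,1,1)=1$, and suppose that for $(abc,a'b'c')=1$
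$$H(aa',bb',cc')=H(a,b,c)H(a',b',c')\Big(\frac a{b'}\Big)\Big(\frac{a'}b\Big)\Big(\frac b{c'}\Big)\Big(\frac{b'}c\Big)\Big(\frac c{a'}\Big)\Big(\frac{c'}a\Big).\tag{2.1}$$
Suppose also that $H(p,1,1)=H(1,p,1)=H(1,1,p)=1$, and that
$$H(p^i,p^j,p^k)\ll_\varepsilon p^{(\frac12+\varepsilon)(i+j+k)-1}\qquad(i+j+k\ge2).\tag{2.2}$$
These are the twisted multiplicativity axiom of [W1] and a quantitative form of its dominance axiom. The function $J$ satisfies them.

**Theorem 3.** *Let $H$ be as above, and let $\Psi$ be any function of $(a,b,c)$ modulo $8$. Then*
$$Z(s_1,s_2,s_3):=\sum_{a,b,c\ \mathrm{odd}}\frac{\Psi(a,b,c)H(a,b,c)}{a^{s_1}b^{s_2}c^{s_3}}$$
*continues meromorphically to the region $\Re s_1,\Re s_2,\Re s_3>\frac{29}{36}$. In this region*
$$Z=Z_0+\frac{Z_1}{s_1-1}+\frac{Z_2}{s_2-1}+\frac{Z_3}{s_3-1}$$
*with each $Z_i$ holomorphic. When the real parts lie in a compact subset of $(\frac{29}{36},\infty)$, we have $Z_i\ll(1+|s_1|+|s_2|+|s_3|)^3$.*

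Thus the continuation reaches points with $\Re(s_1+s_2+s_3)$ arbitrarily close to $\frac52-\frac1{12}$.

The triangle has its own counterpart of the fourth moment. Put
$$\rho(d):=\sum_{mn=d}\Big(\frac mn\Big).$$
The averages of $L(\frac12,\chi_d)^4$, of $\tau(d)L(\frac12,\chi_d)^2$ and of $\rho(d)L(\frac12,\chi_d)$ belong to $\tilde D_4$, $\tilde A_3$ and $\tilde A_2$ respectively. In each case the main term comes from a pole on the convexity boundary. For the last of them we obtain a power saving.

**Theorem 4.** *Let $W$ be smooth and compactly supported in $(0,\infty)$. There are constants $c_1,c_2$, depending on $W$, such that*
$$\sum_{d\ \mathrm{odd}}\mu^2(d)\rho(d)L(\tfrac12,\chi_{8d})W\Big(\frac dX\Big)=c_1X\log X+c_2X+O\big(X^{\frac{23}{24}+\varepsilon}\big).$$
*Here $c_1=\frac2{\pi^2}\prod_{p>2}\big(1-\frac1{p(p+1)}\big)\int_0^\infty W(t)\,dt$.*

We do not reach the expected natural boundary $\Re(s_1+s_2+s_3)=\frac32$. Nor do we obtain a result on the fourth moment itself, since the proof uses the fact that deleting a vertex of the triangle leaves a single edge.

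## 3. Initial reductions

We begin the proof of Theorem 2 by expressing the symmetry of the Jacobi symbol in a form that keeps track of signs.

Let $\mathcal X$ be the set of holomorphic functions $\varphi$ on the upper half-plane with $\varphi(z)^2=cz+d$ for some real row vector $(c,d)\ne0$. This is a double cover of $\mathbb R^2\setminus\{0\}$. Let $G$ be the group of pairs $(g,j)$, where $g\in GL_2^+(\mathbb R)$ and $j\in\mathcal X$ lies over the bottom row of $g$. The product is
$$(g,j)(g',j')=(gg',\,j(g'z)j'(z)).$$
The group $G$ acts on $\mathcal X$ on the right by $\varphi\cdot(g,j)=\varphi(gz)j(z)$, covering the action $v\mapsto vg$ on row vectors. We regard an upper triangular matrix with positive diagonal as an element of $G$ by taking $j>0$. In particular a scalar $t>0$ acts by $\varphi\mapsto\sqrt t\,\varphi$.

For odd $d<0$, define $\left(\frac cd\right)$ to be $\left(\frac c{|d|}\right)$ if $c\ge0$ and $-\left(\frac c{|d|}\right)$ if $c<0$. For $c\neq0$ with $4\mid c$, this symbol has period $|c|$ in $d$. Let $\Gamma=\Gamma_1(4)$. Its set of bottom rows is
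$$V=\{(c,d):\ \gcd(c,d)=1,\ c\equiv0,\ d\equiv1\ (\mathrm{mod}\ 4)\}.$$
For $v=(c,d)\in V$ put $v^*=\left(\frac cd\right)(cz+d)^{1/2}\in\mathcal X$, with the principal square root.

If $\delta\in\Gamma$ has bottom row $v$, then $\theta(\delta z)=v^*(z)\theta(z)$, where $\theta(z)=\sum_n e^{2\pi in^2z}$; see [Sh, §1]. Hence $\delta\mapsto(\delta,v^*)$ embeds $\Gamma$ in $G$, and
$$v^*\delta=(v\delta)^*\qquad(v\in V,\ \delta\in\Gamma).\tag{3.1}$$

Next we define a space containing the twist. Let $\xi$ be the component of $\chi\psi$ modulo $Q$, so that $\xi$ has conductor $f$. Let $V_Q$ be the set of pairs $(c,d)$ modulo $32Q$ with $c\equiv0$, $d\equiv1\pmod4$ and $\gcd(c,d,Q)=1$. Let $\mathcal K$ be the space of functions on $V_Q$ satisfying
$$K(tv)=\xi(t)K(v)\qquad\text{for } t\equiv1\ (\mathrm{mod}\ 32),\ (t,Q)=1.$$
The inner product on $\mathcal K$ is the average over $V_Q$. Its dimension $D$ is the number of orbits of these scalars $t$, so $D\ll Q^{1+\varepsilon}$.

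Call an integer matrix *admissible* if it is congruent to $\left(\begin{smallmatrix}1&*\\0&1\end{smallmatrix}\right)$ modulo $4$ and has determinant prime to $Q$. An admissible $\gamma$ permutes $V_Q$. So the map $K\mapsto K^\gamma$, where $K^\gamma(v)=K(v\gamma)$, is unitary on $\mathcal K$.

Let $\Phi$ be a smooth compactly supported function on $\mathcal X$ which is odd, meaning $\Phi(-\varphi)=-\Phi(\varphi)$. For $g\in G$ and $K\in\mathcal K$ put
$$E_\Phi(g;K):=\sum_{v\in V}K(v)\Phi(v^*g)=:\langle K,\mathbf E_\Phi(g)\rangle .$$
The second equality defines $\mathbf E_\Phi(g)\in\mathcal K$. By (3.1), $\mathbf E_\Phi(\delta g)=\mathbf E_\Phi(g)^\delta$ for $\delta\in\Gamma$.

In the sum of Theorem 2 write $(c,d)=(4m,\pm n)$, with the sign chosen so that $d\equiv1\pmod 4$. Then $\left(\frac cd\right)=\left(\frac mn\right)$. For each sign, the corresponding terms add up to
$$E(X,Y):=E_\Phi(g_0;K),\qquad g_0=\begin{pmatrix}1/(4X)&0\\0&1/Y\end{pmatrix},\qquad K(c,d)=\chi(c/4)\psi(\pm d).$$
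Here $\Phi$ is the odd function with value $W(c,\pm d)$ at $(cz+d)^{1/2}$. We fix the sign, and with it $K$ and $\Phi$, and estimate $E(X,Y)$ for all $X,Y>0$.

Let $p\equiv1\pmod4$ be a prime not dividing $Q$. Put $\alpha=\mathrm{diag}(p^2,1)$ and $\Gamma_p=\Gamma\cap\Gamma_0(p^2)$. We have $\left(\frac{p^2c}d\right)=\left(\frac cd\right)$ for $p\nmid d$, so the inclusion $\alpha\Gamma_p\alpha^{-1}\subset\Gamma$ holds in $G$. Therefore
$$\mathcal M_p:=\Gamma\alpha\Gamma=\bigsqcup_{\delta\in\Gamma_p\backslash\Gamma}\Gamma\alpha\delta .$$
The same decomposition holds for the underlying matrices, so an element of $\mathcal M_p$ is determined by its matrix. The following is a form of Shimura's Hecke operator $T(p^2)$.

**Lemma 1.** *We have*
$$\sum_{\gamma\in\Gamma\backslash\mathcal M_p}E_\Phi(\gamma g_0;K^\gamma)=E(X,Y)+\chi\psi(p^2)\,p^2E(X/p^2,Y/p^2).$$

*Proof.* Let $w=(c,d)\in V$. We express $w^*\alpha$ in terms of a vector $u=(u_1,u_2)\in V$.

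- If $p\nmid d$, then $w^*\alpha=u^*$ with $u=(p^2c,d)$.
- If $d=pd'$ with $p\nmid d'$, put $u=(pc,d')$. By reciprocity $\left(\frac cd\right)=\left(\frac{cd'}p\right)\left(\frac{pc}{d'}\right)$, so $w^*\alpha=\left(\frac{cd'}p\right)\sqrt p\,u^*$.
- If $p^2\mid d$, then $w^*\alpha=p\,u^*$ with $u=(c,d/p^2)$.

In these cases $u$ runs once over the elements of $V$ with $p^2\mid u_1$, with $p\,\|\,u_1$, and with $p\nmid u_1$, respectively. Accordingly put
$$\omega_0(u)=1_{p^2\mid u_1},\qquad \omega_1(u)=1_{p\mid u_1}\Big(\frac{(u_1/p)u_2}p\Big),\qquad\omega_2(u)=1_{p\nmid u_1}.$$
These functions are periodic modulo $p^2$ and invariant under $\Gamma_p$. By (3.1), for any odd compactly supported $F$,
$$\sum_{\delta\in\Gamma_p\backslash\Gamma}\ \sum_{w\in V}F(w^*\alpha\delta)=\sum_{j=0}^2\sum_{v\in V}F(p^{j/2}v^*)\sum_{\delta\in\Gamma_p\backslash\Gamma}\omega_j(v\delta^{-1}).$$
The group $\Gamma$ is transitive on the primitive vectors modulo $p^2$, and $[\Gamma:\Gamma_p]=p(p+1)$. So the innermost sum is $p(p+1)$ times the mean of $\omega_j$ over those vectors. For $j=0,1,2$ it equals $1$, $0$ and $p^2$.

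Only points $\varphi$ lying over integer vectors occur. If $\varphi$ lies over $v$, take $F(\varphi)=K(v)\Phi(\varphi g_0)$, and use $K(p^2v)=\chi\psi(p^2)K(v)$. ∎

Let $P=C_0q^{1/6}(\log3Q)^2$, with $C_0$ a large constant. Let $\mathcal P$ be the set of primes $p\equiv1\pmod4$ in $[P,2P]$ which do not divide $Q$. Then $|\mathcal P|\gg P/\log P$. Put $\mathcal M=\bigcup_{p\in\mathcal P}\mathcal M_p$ and
$$\mathcal S:=\sum_{\gamma\in\Gamma\backslash\mathcal M}E_\Phi(\gamma g_0;K^\gamma).$$

Fix a small ball $\Omega$ about the identity of $G$. Let $\mathcal D$ run over the monomials of degree at most $3$ in a basis of left-invariant vector fields. Since $\dim G=4$, evaluation at the identity is bounded on the Sobolev space $H^3(\Omega)$. By the Riesz representation theorem there are fixed functions $k_{\mathcal D}\in L^2(G)$, supported in $\Omega$, such that every smooth $F$ satisfies
$$F(g)=\sum_{\mathcal D}\int_Gk_{\mathcal D}(h)\,(\mathcal DF)(gh)\,dh .$$
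We have $\mathcal DE_\Phi=E_{\mathcal D\Phi}$. The function $\mathcal D\Phi$ is odd, is $O(U^3)$, and is supported over vectors of length $\asymp1$.

Applying this formula to each term of $\mathcal S$ and folding the integral gives
$$\mathcal S=\sum_{\mathcal D}\int_{\Gamma\backslash G}\langle\mathbf K_{\mathcal D}(g),\mathbf E_{\mathcal D\Phi}(g)\rangle\,dg,\qquad\mathbf K_{\mathcal D}(g):=\sum_{\gamma\in\mathcal M}k_{\mathcal D}(g_0^{-1}\gamma^{-1}g)K^\gamma .$$
The integrand is $\Gamma$-invariant because $\mathbf K_{\mathcal D}(\delta g)=\mathbf K_{\mathcal D}(g)^\delta$. It vanishes unless $\det g\asymp P^2/(XY)$. By Cauchy's inequality,
$$\mathcal S\ll\sqrt{\mathcal I\mathcal A},\tag{3.2}$$
where
$$\mathcal I=\max_{\mathcal D}\int_{\substack{\Gamma\backslash G\\ \det g\asymp P^2/(XY)}}\|\mathbf E_{\mathcal D\Phi}(g)\|^2dg,\qquad\mathcal A=\max_{\mathcal D}\int_{\Gamma\backslash G}\|\mathbf K_{\mathcal D}(g)\|^2dg .$$

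## 4. The mean square $\mathcal I$

Write $G=\mathbb R_{>0}\times G^1$, where $G^1$ is the subgroup of determinant one.

**Lemma 2.** *Let $F$ be an odd smooth function on $\mathcal X$, with $|F|\le1$, supported over vectors of length $\asymp1$. For all $M>0$,*
$$\int_{\Gamma\backslash G^1}\|\mathbf E_F(M^{-1/2}g)\|^2\,dg\ll DM\Big(1+\frac{\sqrt{fM}}Q\Big).$$

Before giving the proof we note the consequence. Taking $M\asymp XY/P^2$ and integrating over the determinant, we obtain
$$\mathcal I\ll U^6Q^\varepsilon\,\frac{XY}{P^2}\Big(Q+\frac{\sqrt{fXY}}P\Big).\tag{4.1}$$

*Proof of Lemma 2.* Let $F_1(\varphi)=F(\varphi\cdot M^{-1/2})$, which is supported over vectors of length $\asymp\sqrt M$. Use the orthonormal basis of $\mathcal K$ whose members are supported on single orbits. This gives
$$\|\mathbf E_F(M^{-1/2}g)\|^2=D\sum_{\substack{v,v'\in V\\ v\equiv tv'\ (32Q)}}\xi(t)F_1(v^*g)\overline{F_1(v'^*g)},$$
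with $t$ as in the definition of $\mathcal K$.

Let $e=(0,1)$. Its stabilizer $\Gamma_\infty$ consists of the matrices $n(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$ with $x\in\mathbb Z$, and $V=e\Gamma$. Unfolding the sum over $v$, we find that the integral in the lemma equals
$$D\int_{\Gamma_\infty\backslash G^1}F_1(e^*g)\sum_{\substack{v'=(c,d)\in V\\ 32Q\mid c,\ d\equiv1\,(32)}}\bar\xi(d)\,\overline{F_1(v'^*g)}\,dg .$$
Let $u_1,u_2$ be the rows of $g$. Writing $u_1=u_1^0+xu_2$, with $u_1^0$ perpendicular to $u_2$, Haar measure on each sheet is a constant times $du_2\,dx$. The only term with $c=0$ is $v'=e$, and it contributes $O(DM)$.

Now let $c\ne0$. Then $v'^*=\left(\frac cd\right)(cz)^{1/2}\cdot n(d/c)$, and $e^*n(x)=e^*$ for all real $x$. We group $d$ into classes modulo $c$, unfold, and translate $g$ on the left. The contribution of $c$ becomes
$$D\bigg(\sum_{\substack{d\ \mathrm{mod}\ c\\ d\equiv1\,(32)}}\Big(\frac cd\Big)\bar\xi(d)\bigg)\int_{G^1}F_1(e^*g)\,\overline{F_1((cz)^{1/2}\cdot g)}\,dg .$$
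On the support of the integrand, $|u_2|\asymp\sqrt M$ and $|u_1|\asymp\sqrt M/|c|$. Since $\det g=1$, this forces $c\ll M$. It also confines $x$ to an interval of length $O(1/|c|)$, so the integral is $O(M/|c|)$. Thus each $c$ contributes $O(DM)$.

Let $c'$ be the odd part of $|c|$. In the sum over $d$ we have $\left(\frac cd\right)=\left(\frac d{c'}\right)$. So the sum vanishes unless $\left(\frac\cdot{c'}\right)$ agrees with $\xi$ on the units modulo $c'$. In that case $c'=fk^2$ for some $k$. Since $Q$ is squarefree and divides $c'$, we have $(Q/f)\mid k$. Hence $|c|$ is $Q^2/f$ times a square or twice a square. There are $O(\sqrt{fM}/Q)$ such $c\ll M$. ∎

## 5. The amplifier $\mathcal A$

For admissible $\eta$ let $\mathcal C(\eta)=|\langle K,K^\eta\rangle|$.

**Lemma 3.** *Let $\ell\ge1$ be prime to $2Q$. Let $\eta=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ run over the admissible matrices of determinant $\ell^2$ with*
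$$a,d\ll\ell,\qquad b\ll\ell Y/X,\qquad c\ll\ell X/Y .$$
*Then*
$$\sum_\eta\mathcal C(\eta)\ll(q\ell)^\varepsilon\Big(1+\frac{\ell^2}{\sqrt q}+\frac{\ell\lambda}q\Big).$$

*Proof.* By the Chinese remainder theorem, $\mathcal C(\eta)$ is a product of factors indexed by the primes dividing $2Q$. Each factor is at most $1$. Let $r\mid q$ be prime, and let $\chi_r,\psi_r$ be the components of $\chi,\psi$ at $r$. By homogeneity the factor at $r$ is
$$\frac1{r+1}\bigg|\sum_{x\ \mathrm{mod}\ r}\chi_r(x)\,\bar\chi_r(ax+c)\,\bar\psi_r(bx+d)\bigg| .$$
Recall that $\chi_r,\psi_r$ are non-trivial and that $r\nmid ad-bc$.

- If $r\nmid abcd$, the three linear factors have distinct roots. The sum is at most $2\sqrt r$ by Weil's theorem [IK, Theorem 11.23].
- If $r$ divides exactly one of $a,d$, the sum is a Jacobi sum, of size at most $\sqrt r$.
- If $r$ divides exactly one of $b,c$, the sum is at most $1$, by orthogonality.

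In the remaining cases $r\mid(a,d)$ or $r\mid(b,c)$. Putting $e_1=(q,a,d)$ and $e_2=(q,b,c)$, we conclude that
$$\mathcal C(\eta)\ll q^{\varepsilon-\frac12}(e_1e_2)^{\frac12}\quad\text{always},\qquad\mathcal C(\eta)\le e_2/q\quad\text{if }bc=0 .$$

If $bc=0$ then $ad=\ell^2$, which leaves $O(\ell^\varepsilon)$ choices for $(a,d)$. Diagonal matrices contribute $O(\ell^\varepsilon)$. The other triangular matrices contribute
$$\ll\ell^\varepsilon\sum_{0<n\ll\ell\lambda}\frac{(q,n)}q\ll(q\ell)^\varepsilon\,\frac{\ell\lambda}q .$$

If $bc\ne0$, put $n=ad$, which is odd and so non-zero. Both $n$ and $n-\ell^2=bc$ are $O(\ell^2)$, so $n$ determines $\eta$ in $O(\ell^\varepsilon)$ ways. Moreover $e_1^2\mid n$ and $e_2^2\mid n-\ell^2$. Given $e_1$ and $e_2$, the number of possible $n$ is therefore $\ll\ell^2/\max(e_1,e_2)^2\le\ell^2/(e_1e_2)$. Summing over $e_1,e_2\mid q$ gives $O((q\ell)^\varepsilon\ell^2q^{-1/2})$. ∎

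Opening the square in $\mathcal A$ and unfolding one of the sums, we obtain
$$\mathcal A\ll\sum_{\gamma\in\Gamma\backslash\mathcal M}\ \sum_{\substack{\gamma'\in\mathcal M\\ g_0^{-1}\gamma^{-1}\gamma'g_0\in\Omega\Omega^{-1}}}|\langle K^\gamma,K^{\gamma'}\rangle| .$$
Suppose $\gamma\in\mathcal M_p$ and $\gamma'\in\mathcal M_{p'}$, and let $\eta$ be the matrix $p^2\gamma^{-1}\gamma'$. It is admissible, and it satisfies the conditions of Lemma 3 with $\ell=pp'$. The summand equals $\mathcal C(\eta)$.

We count the pairs $(\Gamma\gamma,\gamma')$ which give the same $p,p',\eta$. Clearly $\gamma$ and $\eta$ determine $\gamma'$. The coset $\Gamma\gamma$ is determined by the lattice $\mathbb Z^2\gamma=\mathbb Zv+p^2\mathbb Z^2$, that is, by a point $v\in\mathbb P^1(\mathbb Z/p^2\mathbb Z)$. Since $\gamma\eta=p^2\gamma'$, this point satisfies $v\eta\equiv0\pmod{p^2}$.

Write $\eta=p^j\eta'$ with $\eta'\not\equiv0\pmod p$. If $p\neq p'$ then $j=0$, because $\gamma'$ is invertible modulo $p$. If $p=p'$ then $j\le2$. The congruence $v\eta'\equiv0\pmod{p^{2-j}}$ determines the point $v$ modulo $p^{2-j}$, so there are at most $2p^j$ choices. Also $\mathcal C(\eta)=\mathcal C(\eta')$, and $\eta'$ satisfies the conditions of Lemma 3 with $\ell=pp'/p^j$.

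There are $O(P^2)$ pairs $(p,p')$ with $j=0$, and $O(P)$ with $j=1$ or $2$. Lemma 3 now gives
$$\mathcal A\ll Q^\varepsilon\bigg(P^2\Big(1+\frac{P^4}{\sqrt q}+\frac{P^2\lambda}q\Big)+P^2\Big(1+\frac{P^2}{\sqrt q}+\frac{P\lambda}q\Big)+P^3\Big(1+\frac\lambda q\Big)\bigg),$$
and so
$$\mathcal A\ll Q^\varepsilon P^4\Big(\frac1P+\frac{P^2}{\sqrt q}+\frac\lambda q\Big).\tag{5.1}$$

*Completion of the proof of Theorem 2.* Combining (3.2), (4.1) and (5.1) with our choice of $P$, we find that
$$\frac{\mathcal S}{|\mathcal P|\sqrt{XY}}\ll\Delta(X,Y):=U^3Q^\varepsilon\Big(Q^{\frac12}+\frac{(fXY)^{\frac14}}{q^{\frac1{12}}}\Big)\Big(\frac1{q^{\frac1{12}}}+\frac{\lambda^{\frac12}}{q^{\frac12}}\Big).$$
Put $E_0(X,Y)=|E(X,Y)|/\sqrt{XY}$. By Lemma 1,
$$E_0(X,Y)\le\max_{p\in\mathcal P}E_0(X/p^2,Y/p^2)+O(\Delta(X,Y)).$$
Dividing $X$ and $Y$ by $p^2$ leaves $\lambda$ unchanged and decreases $\Delta$. Also $E_0(X,Y)=0$ once $X<\frac12$. Iterating $O(\log2X)$ times gives $E_0(X,Y)\ll\Delta(X,Y)\log2X$, which proves the theorem. ∎

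## 6. The triple sum

We treat boxes of all shapes, and we allow twists, since both are needed in Section 7.

**Proposition.** *Let $R$ be odd and squarefree, and let $\psi_1,\psi_2,\psi_3$ be real characters modulo $8R$. Let $w_1,w_2,w_3$ be smooth and supported in $[\frac12,2]$, with $w_i^{(j)}\ll U^j$ for $j\le3$. For $A,B,C\ge1$,*
$$\sum_{a,b,c}J(a,b,c)\psi_1(a)\psi_2(b)\psi_3(c)\,w_1\Big(\frac aA\Big)w_2\Big(\frac bB\Big)w_3\Big(\frac cC\Big)=M+O\big(U^3R^{\frac12+\varepsilon}(ABC)^{\frac{29}{36}+\varepsilon}\big).$$
*Here $M=0$ unless one of $A,B,C$ exceeds the product of the other two. If $C>AB$, then*
$$M=\sum_{a,b=\square}\vartheta(a,b)\,w_1\Big(\frac aA\Big)w_2\Big(\frac bB\Big)\int_0^\infty w_3\Big(\frac tC\Big)dt,\tag{6.1}$$
*where $\vartheta(a,b)$ is the mean value over $c$ of $J(a,b,c)\psi_1(a)\psi_2(b)\psi_3(c)$. Analogous formulas hold if $A>BC$ or $B>AC$.*

*Proof.* By quadratic reciprocity, permuting $a,b,c$ multiplies $J$ by a function of $(a,b,c)$ modulo $4$. Such a function is a linear combination of real characters. So we may assume $A\le B\le C$.

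Suppose first that $C>(AB)^{7/8}$. We may assume that $a$, $b$ and $2R$ are pairwise coprime. Then $c\mapsto\left(\frac bc\right)\left(\frac ca\right)\psi_3(c)$ is a character modulo $8abR$, and it is non-principal unless $a$ and $b$ are both squares. Apply the Pólya–Vinogradov inequality to the non-principal characters and Möbius inversion to the principal ones. The sum then equals the right side of (6.1), with error
$$O\big(UR^{\frac12+\varepsilon}(AB)^{\frac32+\varepsilon}\big).$$
This is acceptable because $\frac78>\frac{25}{29}$. The right side of (6.1) is $O(C\sqrt{AB})$, which is absorbed by the error term when $C\le AB$.

Now suppose that $C\le(AB)^{7/8}$. Fix $a$ prime to $2R$, and write $a=a_1a_2^2$ with $a_1$ squarefree. Apply Theorem 2 to the sum over $(b,c)$, with
$$\chi(b)=\Big(\frac ab\Big)\psi_2(b),\qquad\psi(c)=\Big(\frac ca\Big)\psi_3(c),\qquad Q=R\prod_{p\mid a}p,\qquad q=a_1 .$$
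Here $Q\le Ra_1a_2$, $f\le R$ and $\lambda=C/B$. Apart from a factor $U^3R^{1/2+\varepsilon}C^\varepsilon$, the sum over $(b,c)$ is
$$\ll\sqrt{BC}\,\Big(a_1^{\frac5{12}}a_2^{\frac12}+a_2^{\frac12}\lambda^{\frac12}+(BC)^{\frac14}a_1^{-\frac16}+(BC)^{\frac14}\lambda^{\frac12}a_1^{-\frac7{12}}\Big).$$
Summing over $a_1a_2^2\le2A$ gives
$$\ll A^{\frac{17}{12}}(BC)^{\frac12}+AC+A^{\frac56}(BC)^{\frac34}+A^{\frac12}B^{\frac14}C^{\frac54}.$$
Divide each term by $(ABC)^{29/36}$ and raise it to the power $36$. The results are
$$\frac{A^{22}}{(BC)^{11}},\qquad\frac{(AC)^7}{B^{29}},\qquad\frac A{(BC)^2},\qquad\frac{C^{16}}{A^{11}B^{20}} .$$
Each is at most $1$, since $A\le B\le C\le(AB)^{7/8}$. ∎

Fix a smooth non-decreasing function $\nu$ with $\nu(x)=0$ for $x\le1$ and $\nu(x)=1$ for $x\ge2$. Put $w(x)=\nu(2x)-\nu(x)$. Then $\sum_Aw(x/A)=1$ for $x\ge1$, where $A$ runs over $1,2,4,\dots$.

*Proof of Theorem 1.* Let $F$ be smooth and compactly supported on $[0,\infty)$, with $F^{(j)}\ll U^j$. Insert this partition of unity in each variable, and apply the Proposition with $R=1$. Each main term is $O(N^2)$, so
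$$\sum_{a,b,c\ \mathrm{odd}}J(a,b,c)F\Big(\frac aN\Big)F\Big(\frac bN\Big)F\Big(\frac cN\Big)\ll U^3N^{\frac{29}{12}+\varepsilon}.$$
The same argument applies with a different weight in each variable, and this proves the second assertion.

For the first, choose $0\le F\le1$ with $F=1$ on $[0,1-1/U]$ and $F=0$ on $[1,\infty)$. Replace the three sharp cutoffs by $F$, one at a time. Each step affects $O(1+N/U)$ values of one variable. For each such value, (1.1) bounds the sum over the other two variables by $N^{3/2+\varepsilon}$. Hence, for $U\le N$,
$$T(N)\ll N^\varepsilon\big(U^3N^{\frac{29}{12}}+N^{\frac52}/U\big),$$
and we take $U=N^{1/48}$. ∎

## 7. The Dirichlet series

*Proof of Theorem 3.* Write $\sigma_i=\Re s_i$. We first consider
$$Z_R(s_1,s_2,s_3)=\sum_{a,b,c}\frac{J(a,b,c)\psi_1(a)\psi_2(b)\psi_3(c)}{a^{s_1}b^{s_2}c^{s_3}},$$
with characters as in the Proposition. Insert the partition of unity. The contribution of the box $(A,B,C)$ is $A^{-s_1}B^{-s_2}C^{-s_3}$ times the sum in the Proposition, with $w_i(x)=w(x)x^{-s_i}$ and $U=1+|s_1|+|s_2|+|s_3|$. Each error term is entire. Their sum converges locally uniformly for $\sigma_i>\frac{29}{36}$, and it is $O(U^3R^{1/2+\varepsilon})$.

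Next consider the main terms with $C>AB$. The sum of $w(t/C)$ over such $C$ is $\nu(t/(AB))$. For $\sigma_i>1$, integration by parts shows that these main terms add up to
$$\frac1{s_3-1}\int_1^2\nu'(t)t^{1-s_3}dt\ \sum_{A,B}(AB)^{1-s_3}\sum_{a,b=\square}\frac{\vartheta(a,b)}{a^{s_1}b^{s_2}}\,w\Big(\frac aA\Big)w\Big(\frac bB\Big).$$
The summand for $(A,B)$ is $O(A^{3/2-\sigma_1-\sigma_3}B^{3/2-\sigma_2-\sigma_3})$, so the series converges for $\sigma_i>\frac34$. The other two families of main terms are treated in the same way. Thus $Z_R$ satisfies the conclusion of Theorem 3, with an extra factor $R^{1/2+\varepsilon}$ in the bound.

Now let $h$ be the function satisfying (2.1), with $h(1,1,1)=1$, which equals $H-J$ at every other triple $(p^i,p^j,p^k)$. It vanishes when $i+j+k=1$, and it satisfies (2.2). Write $H=J+h$ at each prime and expand by (2.1). This gives
$$H(a,b,c)=\sum h(a_0,b_0,c_0)J(a',b',c')\Big(\frac{a_0}{b'}\Big)\Big(\frac{a'}{b_0}\Big)\Big(\frac{b_0}{c'}\Big)\Big(\frac{b'}{c_0}\Big)\Big(\frac{c_0}{a'}\Big)\Big(\frac{c'}{a_0}\Big).$$
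The sum is over $a=a_0a'$, $b=b_0b'$, $c=c_0c'$ with $(a_0b_0c_0,a'b'c')=1$.

Fix $(a_0,b_0,c_0)$, and let $R$ be the product of the primes dividing $a_0b_0c_0$. The six symbols, together with the coprimality condition, form real characters of $a',b',c'$ modulo $8R$. Also $\Psi$ is a linear combination of real characters modulo $8$. So the sum over $a',b',c'$ is a bounded linear combination of series $Z_R$.

It remains to sum over $a_0,b_0,c_0$. Let $\sigma=\min\sigma_i>\frac34$. For small $\varepsilon$, (2.2) gives
$$\sum_{a_0,b_0,c_0}\frac{|h(a_0,b_0,c_0)|\,R^{\frac12+\varepsilon}}{(a_0b_0c_0)^\sigma}=\prod_{p>2}\Big(1+O\big(p^{\frac12-2\sigma+3\varepsilon}\big)\Big)<\infty .$$
The theorem follows. ∎

*Proof of Theorem 4.* For odd squarefree $d$, the functional equation gives
$$L(\tfrac12,\chi_{8d})=\frac2{2\pi i}\int_{(1)}\mathcal G(u)\,d^{u/2}L(\tfrac12+u,\chi_{8d})\frac{du}u,\qquad\mathcal G(u)=\Big(\frac8\pi\Big)^{u/2}\frac{\Gamma(\frac14+\frac u2)}{\Gamma(\frac14)} .$$
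Let $\widetilde W$ be the Mellin transform of $W$. The sum in the theorem equals
$$\frac2{(2\pi i)^2}\int_{(1)}\int_{(2)}\mathcal G(u)\widetilde W(s+\tfrac u2)X^{s+\frac u2}Z(s,s,\tfrac12+u)\,ds\,\frac{du}u,\tag{7.1}$$
where
$$Z(s_1,s_2,s_3)=\sum_{m,n,k\ \mathrm{odd}}\frac{\mu^2(mn)\left(\frac mn\right)\left(\frac{8mn}k\right)}{m^{s_1}n^{s_2}k^{s_3}} .$$
By reciprocity the numerator is $\mu^2(mn)J(m,n,k)$ times a function of $(m,k)$ modulo $8$. So Theorem 3 applies.

We compute the residue of $Z$ along $s_1=1$ when $\Re s_2$ and $\Re s_3$ are large. The sum over $m$ has a pole only if $nk$ is a square. Since $n$ is squarefree and prime to $k$, this means that $n=1$ and $k$ is a square. The residue is therefore independent of $s_2$, and it equals
$$\mathcal R(s_3)=\frac4{\pi^2}\sum_{k\ \mathrm{odd}}\frac1{k^{2s_3}}\prod_{p\mid k}\frac p{p+1}=\frac4{\pi^2}\zeta(2s_3)(1-2^{-2s_3})\prod_{p>2}\Big(1-\frac{p^{-2s_3}}{p+1}\Big).$$
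The residue along $s_2=1$ is the same. By Theorem 3 and analytic continuation, $Z(s,s,s_3)$ has at most a simple pole at $s=1$, with residue $2\mathcal R(s_3)$.

In (7.1), first move $u$ to the line $\Re u=\frac{11}{36}+\varepsilon$. No pole is crossed, because for $\Re s=2$ the series in $d$ converges locally uniformly and each $L(s_3,\chi_{8d})$ is entire. Then move $s$ to the line $\Re s=\frac{29}{36}+\varepsilon$. The rapid decay of $\mathcal G$ and $\widetilde W$, with the polynomial bound in Theorem 3, justifies both shifts. The new double integral is $O(X^{23/24+2\varepsilon})$, since $\frac{29}{36}+\frac{11}{72}=\frac{23}{24}$.

The pole at $s=1$ contributes
$$\frac4{2\pi i}\int_{(\frac{11}{36}+\varepsilon)}\mathcal G(u)\widetilde W(1+\tfrac u2)X^{1+\frac u2}\,\mathcal R(\tfrac12+u)\frac{du}u .$$
We move this integral to $\Re u=-\frac14$, where it is $O(X^{7/8})$. The double pole at $u=0$ gives $c_1X\log X+c_2X$, with $c_1$ as stated. ∎
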